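\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\Ah}{{\mathcal A}}
\newcommand{\Cin}{\mathcal C_{\mathrm{in}}}
\newcommand{\Cout}{\mathcal C_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Stable black hole hair]{Stable black hole hair for the spherically symmetric Einstein--Skyrme system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the basis of numerical work, black holes with Skyrme hair have been regarded as stable counterexamples to the no-hair conjecture since the early 1990s. In spherical symmetry, and in an explicit range of parameters, we prove that there are asymptotically flat black holes with Skyrme hair which are nonlinearly asymptotically stable, and that hairy black holes form from regular data. We also show that every finite mass solution with a marginally trapped sphere above the extremal radius settles down to a static black hole. Such a black hole is stable if and only if it locally minimizes the mass at fixed horizon area. The derivative nonlinearities are handled by a cancellation which Chen, McNulty and Sch\"orkhuber used to study blowup. Here it makes the red-shift estimate linear.
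\end{abstract}

\maketitle

\section{Introduction}

According to the no-hair conjecture \cite{RW71}, a black hole formed in gravitational collapse settles down to a state determined by its mass, angular momentum and gauge charges. The classical candidate for a stable counterexample is obtained by coupling Skyrme's model of baryons \cite{S61} to gravity. The unknowns are a Lorentzian metric $g$ in $3+1$ dimensions and a map $\Psi$ into the round sphere $\mathbb S^3$. In suitable units the action is
\begin{equation}\label{action}
\mc S[g,\Psi]=\int\Big(\frac{R_g}{4\kappa}-\frac12\tr S-\frac14\big((\tr S)^2-\tr(S^2)\big)\Big)d\mathrm{vol}_g,\qquad S=g^{-1}\Psi^*g_{\mathbb S^3}.
\end{equation}
The coupling constant $\kappa\in(0,\frac12)$ is fixed throughout.

We consider spherically symmetric metrics and co-rotational maps,
\[
g=-4A\,du\,dv+r^2d\omega^2,\qquad \Psi=(\cos\psi,\omega\sin\psi),\qquad\omega\in\mathbb S^2,
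\]
where $A,r,\psi$ depend on $(u,v)$. Set
\[
w(r,\psi):=r^2+2\sin^2\psi,\qquad V(r,\psi):=\sin^2\psi+\frac{\sin^4\psi}{2r^2},\qquad q:=1-2\kappa V.
\]
The field equations, which are derived in Appendix \ref{AppA}, read
\begin{gather}
\Big(\frac{r_u}{A}\Big)_u=-\frac{\kappa w\psi_u^2}{rA},\qquad \Big(\frac{r_v}{A}\Big)_v=-\frac{\kappa w\psi_v^2}{rA},\label{E1}\\
(rr_v)_u=-Aq,\label{E2}\\
(\log A)_{uv}=-\frac{2r_{uv}}{r}+\frac{2\kappa AV_r}{r}-2\kappa\psi_u\psi_v,\label{E3}\\
(w\psi_u)_v+(w\psi_v)_u-w_\psi\psi_u\psi_v+2AV_\psi=0.\label{E4}
\end{gather}
The Hawking mass $m$ and the functions $N$ and $k$ are defined by
\[
N=1-\frac{2m}{r}=-\frac{r_ur_v}{A},\qquad k=-\frac{A}{r_u}.
\]
Where $r_u<0$, one can use $(v,r)$ as coordinates, and then
\begin{equation}\label{EF}
g=-4k^2N\,dv^2+4k\,dv\,dr+r^2d\omega^2 .
\end{equation}

\subsection{Black holes with Skyrme hair}
If $\psi$, $k$ and $N$ in \eqref{EF} depend only on $r$, the field equations reduce to
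\begin{gather}
m'=\kappa\big(\tfrac12Nw\psi'^2+V\big),\label{constraint}\\
k'=\frac{\kappa}{r}kw\psi'^2,\qquad (kNw\psi')'=k\big(\tfrac12Nw_\psi\psi'^2+V_\psi\big).\label{static}
\end{gather}
A \emph{static black hole} with horizon radius $b$ is a smooth solution on $[b,\infty)$ with $N(b)=0$, $k(b)=1$, $\psi(\infty)=0$ and finite mass $m(\infty)$. It is the Schwarzschild solution if $\psi\equiv0$, and it is called \emph{hairy} otherwise. All horizon radii in this paper are assumed to exceed
\[
\ell:=\sqrt{\kappa/(1-2\kappa)},
\]
the radius at which the solution $\psi\equiv\pi/2$ has an extremal horizon. We use this assumption in the form
\begin{equation}\label{q}
1\ge q\ge q_0:=1-\kappa(2+r_0^{-2})>0\qquad\text{for }r\ge r_0>\ell.
\end{equation}

Hairy solutions were found numerically by Luckock and Moss \cite{LM86} on a fixed background, and by Droz, Heusler and Straumann \cite{DHS91} and Bizo\'n and Chmaj \cite{BC92} for the coupled system. Computations indicate that one branch of them is stable \cite{HDS92,BC92,HSZ93}; see the surveys \cite{VG99,SS05}. We know of no proof that they are nonlinearly stable, or that they arise in collapse. These are the questions addressed here.

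\subsection{The main results}

\subsubsection{Formulation as a characteristic initial value problem}
A \emph{profile} with inner radius $r_0>\ell$ is a continuous, piecewise smooth function $\psi:[r_0,\infty)\to\R$ with $r\psi'\in L^2$ and $\psi(\infty)=0$. Its mass function is the solution of \eqref{constraint} with $m(r_0)=r_0/2$, and its \emph{mass} is $\mc M[\psi]:=m(\infty)$.

\emph{Initial data} consist of a profile $\psi_0$ and a radius $r_1>r_0$ such that $\psi_0$ is smooth on $[r_0,r_1]$ and on $[r_1,\infty)$. We place these two pieces on an ingoing and an outgoing null cone issuing from a sphere of radius $r_1$. The ingoing cone ends at a marginally trapped sphere of radius $r_0$. The metric on the cones is determined by the constraints, see Section \ref{Sec:data}.

We will see that the solution exists up to an apparent horizon $\Ah=\{r_v=0\}$, and that $v$ ranges over $[0,\infty)$ when it is normalized by $k|_\Ah=1$. Let $\Sigma_v$ consist of the ingoing cone at time $v$, taken from the initial outgoing cone to $\Ah$, together with the later part of the initial outgoing cone. As a function of $r$, the restriction of $\psi$ to $\Sigma_v$ is again a profile. We denote it by $\psi^v$. Static black holes extend analytically a little inside their horizons, and we use this extension when comparing them with profiles.

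\begin{definition}\label{Def:settle}
A solution \emph{settles down} to a static black hole $(\psi_*,k_*,N_*)$ with horizon radius $r_+$ if the following holds.
\begin{enumerate}
\item[(a)] There is an event horizon $\{u=u_H\}$. That is, $r\to\infty$ along the outgoing cones with $u<u_H$, and $r\to r_+$ along $u=u_H$. Null infinity is complete, in the sense that Bondi time tends to infinity as $u\to u_H$.
\item[(b)] As $v\to\infty$, we have $\sup|\psi^v-\psi_*|\to0$, and $(\partial_r\psi,k,N)\to(\psi_*',k_*,N_*)$ uniformly on $\Sigma_v\cap\{r\le R\}$ for every $R$.
\item[(c)] The Bondi mass $\lim_{v\to\infty}m(u,v)$ tends to $\mc M[\psi_*]$ as $u\to u_H$.
\end{enumerate}
\end{definition}

Given a static black hole $\psi_*$ with horizon radius $b$, fix any $r_1>b$. For profiles with inner radius $r_0$ close to $b$, put
\[
d(\psi):=|r_0-b|+\|\psi'-\psi_*'\|_{L^\infty(r_0,r_1)}+\|r(\psi'-\psi_*')\|_{L^2(r_0,\infty)} .
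\]
This quantity also controls $\sup|\psi-\psi_*|$.

\begin{definition}
We call $\psi_*$ \emph{asymptotically stable} if for every small $\eps>0$ there is $\delta>0$ with the following property. For all initial data $(\psi_0,r_1)$ with $d(\psi_0)<\delta$, we have $d(\psi^v)\le\eps$ for all $v\ge0$, and the solution settles down to a static black hole $\psi_\infty$ with $d(\psi_\infty)\le\eps$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{Th:main}
Let $n\neq0$ be an integer and let $\sqrt\kappa\le M\le(300n^2)^{-1}$.
\begin{enumerate}
\item[(i)] There is an asymptotically stable static black hole $\psi_*$ of mass $M$ with
\begin{equation}\label{winding}
|\psi_*(4M)-n\pi|<\pi/2.
\end{equation}
In particular, $\psi_*$ is hairy.
\item[(ii)] Consider smooth data $\psi_0(r)$, $r\ge0$, on a complete outgoing light cone with regular vertex, such that $\psi_0=n\pi$ on $[0,3M]$, $r\psi_0'\in L^2$ and $\psi_0(\infty)=0$. Among these there is a nonempty set, open for the distance $\|r(\psi_0'-\tilde\psi_0')\|_{L^2}$, with the following property. The initial cone contains no trapped or marginally trapped sphere, and the solution settles down to a static black hole satisfying \eqref{winding}.
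\end{enumerate}
\end{theorem}

The proof rests on two results which need no smallness assumption.

\begin{theorem}\label{Th:final}
For arbitrary initial data $(\psi_0,r_1)$ with inner radius $r_0>\ell$, the solution settles down to a static black hole with horizon radius $r_+\ge r_0$ and mass at most $\mc M[\psi_0]$. If $r_+\ge1$, this black hole is Schwarzschild.
\end{theorem}

In the next statement, $\psi_{b,a}$ is the static solution with horizon radius $b$ and horizon value $a$, see Lemma \ref{Le:static}.

\begin{theorem}\label{Th:crit}
A static black hole $\psi_*=\psi_{b,a_*}$ is asymptotically stable if and only if there is $\eps_0>0$ such that
\begin{equation}\label{Penrose}
\mc M[\psi]\ge\mc M[\psi_*]\quad\text{for all profiles $\psi$ with inner radius $b$ and $d(\psi)\le\eps_0$.}
\end{equation}
This is the case whenever $J:=\partial_a\psi_{b,a}|_{a=a_*}$ is positive and unbounded on $[b,\infty)$.
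\end{theorem}

We add a few remarks on these statements.
\begin{itemize}
\item The Schwarzschild solution satisfies \eqref{Penrose}, since $\mc M[\psi]\ge b/2$. Thus for $M\ge\sqrt\kappa$ there are at least $1+\lfloor(300M)^{-1/2}\rfloor$ inequivalent stable black holes with the same mass $M$. They have no angular momentum, and the theory has no gauge charges.
\item The function $J$ is a static solution of the linearized equations. The condition on it is the Jacobi form of strict linear stability. Outside the range of Theorem \ref{Th:main}, whose constants are far from optimal, it reduces nonlinear stability to a property of an ODE. Theorem \ref{Th:main} itself uses neither this condition nor any numerical input.
\item All statements concern the co-rotational class. We prove nothing about non-spherical perturbations, rates of convergence, or horizons of radius at most $\ell$.
\end{itemize}

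\subsubsection{On the structure of the Skyrme equation}
Chen, McNulty and Sch\"orkhuber \cite[Section 1.2.2]{CMS23} observed that multiplication by $\sqrt w$ removes both first-order terms from the linearization of the flat Skyrme equation, even around a time-dependent solution. They used this to make a perturbation compact in the study of self-similar blowup. The same cancellation persists for the nonlinear equation on a dynamical spacetime. With
\[
\theta:=\sqrt w\,\psi_v,\qquad\zeta:=\sqrt w\,\psi_u,\qquad f:=V_\psi/\sqrt w,
\]
Equation \eqref{E4} takes either of the forms
\begin{equation}\label{key}
\theta_u=-\frac rw\,r_v\,\zeta-Af,\qquad \zeta_v=-\frac rw\,r_u\,\theta-Af .
\end{equation}
The product $\psi_u\psi_v$ has disappeared, and neither unknown occurs on the right-hand side of its own equation. In the original variables this product competes with the red-shift. In the variables $(\theta,\zeta)$ the red-shift estimate closes by a \emph{linear} Gr\"onwall inequality. It therefore holds for large data and at any finite distance from the horizon.

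For static backgrounds the weight $\sqrt w$ appears earlier, for instance in \cite{BCR07,CDSS17}. Its primitive $\int_0^\psi\sqrt w$ is, up to a power of $r$, the transformation used by Li \cite{L21}. We need the latter in Section \ref{Sec:Bondi}.

\subsubsection{Discussion and related results}
On Minkowski space, the co-rotational Skyrme model is now well understood. Li \cite{L21} proved global regularity, Creek, Donninger, Schlag and Snelson \cite{CDSS17} proved linear stability of the Skyrmion, and Jeong \cite{J26} recently proved soliton resolution in every degree. There the degree is conserved and determines the static solution. Both facts fail in the presence of a black hole, since the field can unwind through the horizon. For perturbative and numerical results on the self-gravitating evolution, see \cite{Z10}.

For the spherically symmetric Einstein--(Maxwell--)scalar field system, convergence to a black hole without hair was established by Christodoulou \cite{C87} and by Dafermos and Rodnianski \cite{DR05}. Asymptotically flat hairy black holes have been constructed rigorously for Yang--Mills fields \cite{SWY93}, where they are unstable \cite{BS96}, and for Klein--Gordon fields \cite{CS17}. With a negative cosmological constant, linearly stable hair is known \cite{W08}. We are not aware of an earlier proof of nonlinear asymptotic stability for an asymptotically flat hairy black hole.

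Several of our tools are borrowed. The description of the exterior follows Dafermos \cite{D05}. The red-shift and $r^p$ estimates originate in \cite{DR05,DR10}, and the formation of a trapped sphere from a thin shell goes back to \cite{C91}. Deriving attraction to static states from a finite energy flux is in the spirit of Komech \cite{K95}. The analytic treatment of the singular points of the static equations is modeled on \cite{BFM94}. That static black holes extremize the mass at fixed area, and that the second variation governs linear stability, is the point of view of \cite{SW92,HW13}.

\subsection{Outline of the proof}

\subsubsection*{The static solutions}
Every horizon radius and horizon value determine a static solution, usually of infinite mass. Analyticity and the first law show that for a given radius only finitely many of them, modulo $\psi\mapsto\psi+\pi$, obey a given mass bound.

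\subsubsection*{The nonlinear evolution}
The flux of $\theta$ through $\Ah$ is bounded by the growth of the horizon radius, hence by the mass. Using \eqref{key}, we show that the solution is close to a static one after any long interval on which this radius is nearly constant. The finiteness just mentioned then forces convergence.

\subsubsection*{Stability and hair}
The mass of $\psi^v$ is conserved and its inner radius cannot decrease. Near a local minimizer of the mass the radius has no room to grow, and this gives stability. Finally, unwinding the field at distance $4M$ costs a mass of order $\kappa/M$, whereas $n$ windings can be carried at a cost of order $\kappa n^2$. This yields invariant classes of profiles, in each of which we maximize the horizon radius.

\subsection{Notation and conventions}
Subscripts $u,v$ denote derivatives in double null coordinates. Subscripts $r,\psi$ denote partial derivatives of explicit functions of $(r,\psi)$. We write $\partial_r=r_u^{-1}\partial_u$ for the derivative along ingoing cones. A \emph{past set} is a set which contains $[0,u]\times[0,v]$ whenever it contains $(u,v)$. The notation $x\lesssim y$ means $x\le Cy$, and $x\simeq y$ means $x\lesssim y\lesssim x$. All constants may depend on $\kappa$.

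\section{First-order formulation}\label{Sec:first}

Since $w_r=2r$, Equation \eqref{E4} can be written as
\[
2w\psi_{uv}+w_\psi\psi_u\psi_v+2r(r_u\psi_v+r_v\psi_u)+2AV_\psi=0 .
\]
On the other hand, $2\sqrt w\,\theta_u=2w\psi_{uv}+w_\psi\psi_u\psi_v+2rr_u\psi_v$. This proves the first equation in \eqref{key}, and the second follows by symmetry. From \eqref{E1} and \eqref{E2} we obtain
\begin{equation}\label{mass}
m_u=\kappa\Big(-\frac{r_v}{2A}\zeta^2+Vr_u\Big),\qquad m_v=\kappa\Big(-\frac{r_u}{2A}\theta^2+Vr_v\Big).
\end{equation}
Along any radial null ray on which $r$ is a coordinate, \eqref{mass} is exactly \eqref{constraint}.

Where $r_u<0$ we introduce
\[
h:=rr_v=rkN,\qquad Y:=\frac{\zeta}{rr_u}=\frac{\sqrt w}{r}\,\partial_r\psi .
\]
Then \eqref{E1}, \eqref{E2} and \eqref{key} give the radial equations
\begin{equation}\label{R}
\partial_r\psi=\frac{rY}{\sqrt w},\qquad\partial_rk=\kappa rkY^2,\qquad\partial_rh=kq,\qquad\partial_r\theta=kf-\frac{rhY}{w}.
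\end{equation}
Since $(\log|rr_u|)_v=kq/r$, they also give the transport equation
\begin{equation}\label{T}
Y_v+\frac{kq}{r}Y=\frac{kf}{r}-\frac\theta w .
\end{equation}

\subsection{Profiles and initial data}\label{Sec:data}
For a profile $\psi$ put $K(r):=\exp\big(\kappa\int_{r_0}^rw\psi'^2s^{-1}ds\big)$. Equation \eqref{constraint} is equivalent to each of
\begin{equation}\label{K}
\big(K(r-2m)\big)'=Kq,\qquad (Km)'=\kappa K\big(\tfrac12w\psi'^2+V\big).
\end{equation}
By \eqref{q}, we have $0<N<1$ for $r>r_0$. Hence $m$ is nondecreasing and
\begin{equation}\label{Mbound}
\frac{r_0}{2}\le\mc M[\psi]\le\frac{r_0}{2}+\kappa\int_{r_0}^\infty\big(\tfrac12w\psi'^2+V\big)dr .
\end{equation}
The integral is finite by Hardy's inequality $\|\psi\|_{L^2}\le2\|r\psi'\|_{L^2}$. The second identity in \eqref{K} shows that $\mc M$ depends continuously on $r_0$ and on $r\psi'\in L^2$. If $\mc M[\psi]\le M$, then $N\ge\frac12$ on $[4M,\infty)$, and so
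\begin{equation}\label{tail}
r\psi(r)^2\le\int_r^\infty w\psi'^2\,ds\le\frac4\kappa\big(M-m(r)\big)\qquad\text{for }r\ge4M .
\end{equation}

Given initial data $(\psi_0,r_1)$, let $u_1:=r_1-r_0$, $\Cin:=[0,u_1]\times\{0\}$ and $\Cout:=\{0\}\times[0,\infty)$. We prescribe
\[
r|_{\Cin}=r_1-u,\qquad r|_{\Cout}=r_1+K(r_1)N(r_1)v,\qquad A=K(r),\qquad\psi=\psi_0(r).
\]
Then each constraint in \eqref{E1} holds on its cone. The Hawking mass equals the mass function of $\psi_0$ at the corner, and therefore on both cones by \eqref{mass}. In particular $r_u<0$ and $r_v\ge0$ there, and $r_v$ vanishes only at $(u_1,0)$.

\subsection{The region outside the apparent horizon}
For $U=(\log r,\log A,\psi)$, Equations \eqref{E2}--\eqref{E4} have the form $U_{uv}=Q(U)[U_u,U_v]+G(U)$ with $Q(U)$ bilinear. We use the standard local theory for such systems, which follows by Picard iteration. There is a unique maximal smooth solution, defined on a relatively open past set $\mc Q\subset[0,u_1]\times[0,\infty)$ containing both cones. A point $(u,v)$ belongs to $\mc Q$ if $U$ is defined and bounded in $C^1$ on $[0,u)\times[0,v)$. The constraints propagate, see Appendix \ref{AppA}. Let
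\[
\mc R:=\{(u,v)\in\mc Q:r_v\ge0\}.
\]

\begin{lemma}\label{Le:closed}
Consider any smooth characteristic data satisfying the constraints, with $r_u<0$, $r_v\ge0$ and $r\ge r_0>\ell$ on $\Cin\cup\Cout$. Then $r_u<0$ in $\mc Q$, and $\mc R$ is a past set, closed in $\R^2$, on which $r\ge r_0$.
\end{lemma}

\begin{proof}
By \eqref{E1}, $r_u/A$ is nonincreasing in $u$ and $r_v/A$ is nonincreasing in $v$. Thus $r_u<0$. If $(u,v)\in\mc R$, then $\{u\}\times[0,v]\subset\mc R$, so $r\ge r_0$ on $[0,u]\times[0,v]$. By \eqref{E2} and \eqref{q} we have $h_u<0$ on this rectangle, which therefore lies in $\mc R$.

To prove closedness, it suffices to bound $U$ in $C^1$ on $\mc R\cap\{v\le v'\}$ for each $v'$. The nonnegative functions $r$, $h$ and $k$ are nonincreasing in $u$, hence bounded. From $(\log|rr_u|)_v=kq/r$ we get $|r_u|\simeq1$, so $A=k|r_u|$ is bounded. Now \eqref{key} is a linear system for $(\theta,\zeta)$ with bounded coefficients and sources. By Gr\"onwall's inequality in $u+v$, both $\theta$ and $\zeta$ are bounded. Then so is the right-hand side of \eqref{E3}, which bounds $\log A$ in $C^1$.
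\end{proof}

\begin{proposition}\label{Pr:AH}
For initial data $(\psi_0,r_1)$ of mass $M$, there is a smooth nonincreasing function $u_\Ah>0$ such that $\mc R=\{0\le u\le u_\Ah(v)\}$. In $\mc R$, the function $r_v$ vanishes exactly on the graph $\Ah$ of $u_\Ah$. Each $\psi^v$ is a profile whose mass function is the Hawking mass. In particular, $\mc M[\psi^v]=M$.
\end{proposition}

\begin{proof}
By Lemma \ref{Le:closed}, each $v$-section of $\mc R$ is an interval $[0,u_\Ah(v)]$, and $u_\Ah$ is nonincreasing. At the right endpoint $r_v=0$. If $u_\Ah(v)<u_1$, this holds because $\mc Q$ is open. Otherwise it holds because $r_v\le0$ on $u=u_1$ by \eqref{E1}. Since $r_v>0$ on $\Cout$, we have $u_\Ah>0$. Since $h_u<0$, the zero is unique, and it is smooth in $v$ by the implicit function theorem. The last two statements follow from \eqref{mass} and $2m|_\Ah=r$.
\end{proof}

We now reparametrize $v$ so that $k=1$ on $\Ah$. Its range becomes an interval $[0,v_\infty)$. A subscript $\Ah$ indicates restriction to $\Ah$, viewed as a function of $v$. Differentiating $2m_\Ah=r_\Ah$ and $\psi_\Ah$, we find from \eqref{mass} that
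\begin{equation}\label{area}
q\,\frac{dr_\Ah}{dv}=\kappa\theta_\Ah^2,\qquad\sqrt w\,\frac{d\psi_\Ah}{dv}=\theta_\Ah+r_\Ah Y_\Ah\frac{dr_\Ah}{dv} .
\end{equation}
Thus $r_\Ah$ is nondecreasing, with limit $r_+\le2M$, and
\begin{equation}\label{flux}
\kappa\int_{v_1}^{v_2}\theta_\Ah^2\,dv\le r_\Ah(v_2)-r_\Ah(v_1)\le2M .
\end{equation}
By \eqref{R}, the function $k$ is nondecreasing in $r$, and in $\mc R$ we have
\begin{equation}\label{kh}
k\ge1,\qquad q_0\big(r-r_\Ah(v)\big)\le h\le rk .
\end{equation}

\section{The static solutions}

The static equations \eqref{constraint}--\eqref{static} are equivalent to \eqref{R} together with $\theta=hY$. Note that they imply
\begin{equation}\label{Tstatic}
\frac hrY'+\frac{kq}{r}Y=\frac{kf}{r}-\frac\theta w .
\end{equation}

\subsection{Solutions with a regular horizon}

\begin{lemma}\label{Le:static}
For $\rho>\ell$ and $a\in\R$ there is a unique smooth static solution on $[\rho,\infty)$ with $(\psi,k,h)(\rho)=(a,1,0)$. We label it by the subscript $\rho,a$. It extends to a real analytic function of $(r,\rho,a)$ on a neighborhood of $\{r\ge\rho>\ell\}$. Moreover, $Y_{\rho,a}$ is bounded uniformly in $r\ge\rho$ and $a$, as long as $\rho$ stays away from $\ell$.
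\end{lemma}

\begin{proof}
Fix $(\rho_0,a_0)$ and let $z=r-\rho$. Consider holomorphic functions $Y(z,\rho,a)$ on the polydisc of radius $\eps$ about $(0,\rho_0,a_0)$, bounded by $1+|(f/q)(\rho_0,a_0)|$. Given such a $Y$, solve \eqref{R} for $(\psi,k,h,\theta)$ with the values $(a,1,0,0)$ at $z=0$. Then
\[
h/z=q(\rho_0,a_0)+O(\eps),\qquad\theta/z=f(\rho_0,a_0)+O(\eps).
\]
Both quotients depend on $Y$ with Lipschitz constant $O(\eps)$ in the supremum norm. So $Y\mapsto\theta/h$ is a contraction for small $\eps$, which gives a local analytic solution. The same argument for continuous functions on $[\rho,\rho+\eps]$ gives uniqueness.

For $r>\rho$ we have $\theta'=kf-r\theta/w$. Hence $|\theta|\le\int_\rho^rk|f|\lesssim\int_\rho^rkq=h$, that is, $|Y|\lesssim1$. By \eqref{R}, the solution exists for all $r\ge\rho$.
\end{proof}

By uniqueness, $\psi_{\rho,a+\pi}=\psi_{\rho,a}+\pi$. Since $N>0$ for $r>\rho$, the function $m_{\rho,a}$ is nondecreasing. We set
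\[
\mu(\rho,a):=\sup_{r\ge\rho}m_{\rho,a}(r)\in(0,\infty].
\]
This function is lower semicontinuous. If it is finite, then $w\psi'^2$ and $V$ are integrable, so $\psi_{\rho,a}$ tends to a multiple of $\pi$. After subtracting this multiple we have a static black hole. For $a=\pi/2$ the function $\psi$ is constant, and $\mu(\rho,\pi/2)=\infty$.

\subsection{The first law and discreteness}
Let a dot denote the derivative, at fixed $r$, along a $C^1$ curve of parameters $(\rho,a)$. Differentiating \eqref{constraint} gives
\[
\dot m'+\frac{\kappa w\psi'^2}{r}\dot m=\kappa\Big(Nw\psi'\dot\psi'+\big(\tfrac12Nw_\psi\psi'^2+V_\psi\big)\dot\psi\Big).
\]
By \eqref{static}, this says $(k\dot m)'=\kappa(kNw\psi'\dot\psi)'$. Differentiating $m(\rho)=\rho/2$ gives $\dot m(\rho)=\frac12q(\rho,a)\dot\rho$. Therefore
\begin{equation}\label{firstlaw}
\dot m=\kappa Nw\psi'\dot\psi+\frac{q(\rho,a)}{2k}\dot\rho .
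\end{equation}

\begin{proposition}\label{Pr:F}
Let $\mu(\rho_0,a_0)\le M<\infty$. There is a real analytic function $F$ on a neighborhood of $(\rho_0,a_0)$ which vanishes wherever $\mu\le M$. On $\{F=0\}$ the function $\mu$ is finite and continuous, and along every $C^1$ curve in this set
\begin{equation}\label{dmu}
\dot\mu=\frac{q(\rho,a)}{2k_{\rho,a}(\infty)}\dot\rho .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\psi_{\rho_0,a_0}(\infty)=0$. Put $\tau=\log r$, $P=rY$ and $\tilde w=w/r^2$. The static equations become
\[
\frac{dN}{d\tau}=q-N-\kappa NP^2,\qquad\frac{d\psi}{d\tau}=\frac{P}{\sqrt{\tilde w}},\qquad\frac{dP}{d\tau}=\Big(1-\frac qN-\frac1{\tilde w}\Big)P+\frac{V_\psi}{N\sqrt{\tilde w}} .
\]
This is an autonomous system for
\begin{equation}\label{X}
X=(1/r,\ 1-N,\ \psi,\ P),
\end{equation}
analytic near the equilibrium $X=0$. Its linearization there is
\[
X\mapsto(-X_1,\,-X_2,\,X_4,\,2X_3-X_4),
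\]
with eigenvalues $-1,-1,-2,1$. The stable manifold theorem \cite[Chapter 13]{CL55} provides an analytic hypersurface $\{F_0=0\}$ near $0$ which contains all orbits that stay sufficiently close to $0$. Orbits starting on it are uniformly $O(e^{-3\tau/4})$, and so are their derivatives with respect to the initial point in directions tangent to it.

Suppose $\mu(\rho,a)\le M$ and $r\ge8M$. Then $1-N\le2M/r$. By \eqref{tail}, we have $|\psi-\psi(\infty)|\lesssim r^{-1/2}$ and $\int_{4M}^\infty P^2dr\lesssim1$. So $|P|\lesssim r^{-1/2}$ at some point of $[r/2,r]$. On this interval $|dP/d\tau|\lesssim|P|+r^{-1/2}$, and hence $|P(r)|\lesssim r^{-1/2}$. The constants depend only on $M$.

Now fix $R$ large and set $F(\rho,a):=F_0(X_{\rho,a}(R))$ near $(\rho_0,a_0)$. If $\mu(\rho,a)\le M$, then $\psi_{\rho,a}(\infty)=0$ because $\psi_{\rho,a}(R)$ is small. The orbit thus stays close to $0$ for $r\ge R$, and $F(\rho,a)=0$. On $\{F=0\}$ we have, uniformly,
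\[
m'=O(r^{-3/2}),\qquad k'/k=O(r^{-5/2}).
\]
Along curves in this set we also have $Nw\psi'\dot\psi=O(r^{-1/2})$, locally uniformly. The remaining claims follow by letting $r\to\infty$ in $m(r)$ and in \eqref{firstlaw}.
\end{proof}

\begin{corollary}\label{Cor:discrete}
Let $b>\ell$.
\begin{enumerate}
\item[(i)] For every $M<\infty$, the set $\{a:\mu(b,a)\le M\}$ has no accumulation point.
\item[(ii)] If $\mu(b,a_*)<\infty$, then $\mu(\rho,a)\ge\mu(b,a_*)$ for all $(\rho,a)$ near $(b,a_*)$ with $\rho\ge b$.
\end{enumerate}
\end{corollary}

\begin{proof}
The set in (i) is closed. Near an accumulation point, $F(b,\cdot)$ vanishes identically, so $\mu(b,\cdot)$ is constant by \eqref{dmu}. Hence the accumulation points form an open and closed subset of $\R$. It does not contain $\pi/2$, so it is empty.

For (ii), apply Proposition \ref{Pr:F} with $M=\mu(b,a_*)$. Only points of $\{F=0\}$ need to be considered. By (i) and \eqref{dmu}, $a_*$ is an isolated zero of $F(b,\cdot)$. By the Weierstrass preparation theorem and Puiseux's theorem, the set $\{F=0,\ \rho>b\}$ is locally a finite union of analytic graphs $a=a_i(\rho)$ with $a_i(b+)=a_*$. Along each of them $\mu$ increases with $\rho$ by \eqref{dmu}, and it tends to $\mu(b,a_*)$ as $\rho\to b$.
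\end{proof}

\subsection{Large black holes}

\begin{proposition}\label{Pr:bald}
A static black hole with horizon radius $b\ge1$ is Schwarzschild.
\end{proposition}

\begin{proof}
Put $B=k^2N$ and $T=\frac12Nw\psi'^2$, so that $BT=\theta^2/2$. From \eqref{R} we obtain
\[
\big(B(T-V)\big)'=-\frac{2r}{w}BT-B'V-BV_r,\qquad rB'=k^2\big(1-N+2\kappa(T-V)\big).
\]
These identities imply
\[
(r^2B'/k)'=2\kappa k\big(2(1-r^2/w)T-rV_r\big)\ge0 .
\]
Since $B'(b)>0$, it follows that $B'>0$. Consequently,
\[
\big(r^{2/3}B(T-V)\big)'\le r^{-1/3}B\Big[\Big(\frac23-\frac{2r^2}{w}\Big)T-\frac23\sin^2\psi\Big(1-\frac{\sin^2\psi}{r^2}\Big)\Big].
\]
For $r>1$ the right-hand side is nonpositive, and it is negative where $T\ne0$. The function $r^{2/3}B(T-V)$ vanishes at $b$. It also tends to zero along a sequence $r\to\infty$, because $B$ is bounded and $T+V$ is integrable. Hence $T\equiv0$ and $\psi\equiv0$.
\end{proof}

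\section{The nonlinear time evolution}

In this section we fix initial data of mass $M$. The constants in Sections \ref{Sec:red} and \ref{Sec:comp} depend only on the radius $R$ appearing there, on a positive lower bound for $r_0-\ell$, and on upper bounds for $M$ and $\|\psi_0'\|_{L^\infty(r_0,r_1)}$.

\subsection{The red-shift estimate}\label{Sec:red}

\begin{proposition}\label{Pr:red}
For every $R$ we have $|Y|+k+h\lesssim1$ on $\mc R\cap\{r\le R\}$. Moreover, $v_\infty=\infty$.
\end{proposition}

\begin{proof}
Fix $v'<v_\infty$. For $s\in[r_0,R]$ let $y(s)$ be the maximum of $|Y|$ on the compact set $\mc R\cap\{r\le s,\ v\le v'\}$. Integrate the last equation of \eqref{R} starting from $\Ah$. Since $rh/w\le k$ and $k$ is nondecreasing in $r$, we find on this set
\[
|\theta|\lesssim|\theta_\Ah(v)|+k\,\Lambda(s),\qquad\Lambda(s):=1+\int_{r_0}^sy .
\]
Hence the right-hand side of \eqref{T} is $O(|\theta_\Ah|+k\Lambda(s))$.

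Let $(u,v)$ be a point of the set. The outgoing ray from $(u,0)$ to $(u,v)$ stays in the set, and $kq/r\ge q_0k/R$ along it. With $E(t)=\exp\big(-\frac{q_0}{R}\int_t^vk(u,t')dt'\big)$, Equation \eqref{T} gives
\[
|Y(u,v)|\lesssim|Y(u,0)|+\int_0^vE\,|\theta_\Ah|\,dt+\Lambda(s)\int_0^vEk\,dt .
\]
The last integral is at most $R/q_0$. The first integral is bounded by the Cauchy--Schwarz inequality, $k\ge1$ and \eqref{flux}. Thus $y(s)\lesssim1+\int_{r_0}^sy$, and Gr\"onwall's inequality bounds $y(R)$ independently of $v'$. The bounds on $k$ and $h$ follow from \eqref{R}.

By \eqref{tail}, $\log k$ increases by at most $1$ along an ingoing cone in the region $r\ge4M$. So $r_v=kN$ is bounded on all of $\mc R$. Since $r\to\infty$ along $\Cout$, we conclude that $v_\infty=\infty$.
\end{proof}

\subsection{Comparison with static solutions}\label{Sec:comp}
Let $0\le v_1\le v_2$ and put
\[
\rho:=r_\Ah(v_1),\qquad a:=\psi_\Ah(v_2),\qquad\delta:=r_\Ah(v_2)-r_\Ah(v_1)\le 2M.
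\]
By \eqref{area}, \eqref{flux} and Proposition \ref{Pr:red},
\begin{equation}\label{drift}
|\psi_\Ah(v)-a|\lesssim\sqrt\delta\,\big(1+\sqrt{v_2-v}\big)\qquad\text{for }v_1\le v\le v_2 .
\end{equation}
A bar denotes the static solution with parameters $(\rho,a)$, evaluated at $r(u,v)$. It is defined on $\mc R\cap\{v\ge v_1\}$, since $r\ge\rho$ there.

\begin{proposition}\label{Pr:comp}
Let $R\ge2M$ and $\gamma=q_0/(2R)$. Let $D_1$ be the supremum of $|Y-\bar Y|$ over $\mc R\cap\{v=v_1,\ r\le R\}$. Then on $\mc R\cap\{v=v_2,\ r\le R\}$,
\[
|\psi-\bar\psi|+|k-\bar k|+|h-\bar h|+|Y-\bar Y|\lesssim e^{-\gamma(v_2-v_1)}D_1+\sqrt\delta .
\]
\end{proposition}

\begin{proof}
Set
\[
D:=Y-\bar Y,\qquad W:=\big(\psi-\bar\psi,\ k-\bar k,\ h-\bar h,\ \theta-\theta_\Ah(v)-\bar\theta\big).
\]
For $\rho\le s\le R$ let $\|\cdot\|_s$ be the supremum of $e^{-\gamma(v_2-v)}|\cdot|$ over $\mc R\cap\{v_1\le v\le v_2,\ r\le s\}$. By Lemma \ref{Le:static} and periodicity in $a$, the functions $\bar k,\bar h,\bar\theta,\bar Y$ and the $r$-derivatives of all barred quantities are uniformly bounded for $r\le R$.

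The right-hand sides of \eqref{R} do not contain $\theta$. By Proposition \ref{Pr:red}, they are uniformly Lipschitz in $(\psi,k,h,Y)$ on the relevant range. Hence $|\partial_rW|\lesssim|W|+|D|$. On $\Ah$ we have $|W|\lesssim|\psi_\Ah-a|+\delta$. Integrating in $r$ and using \eqref{drift}, we obtain
\begin{equation}\label{W}
\|W\|_s\lesssim\sqrt\delta+\int_\rho^s\|D\|_{s'}\,ds' .
\end{equation}
Next, $\bar Y_v=\bar Y'h/r$. Subtracting \eqref{Tstatic} from \eqref{T} therefore gives
\[
D_v+\frac{kq}{r}D=-\frac{\theta_\Ah}{w}+O(|W|).
\]
We integrate along outgoing rays, starting at $v=v_1$. Since $kq/r\ge2\gamma$, we get from \eqref{flux}
\[
\|D\|_s\lesssim e^{-\gamma(v_2-v_1)}D_1+\sqrt\delta+\|W\|_s .
\]
Insert \eqref{W} and apply Gr\"onwall's inequality in $s$.
\end{proof}

\begin{corollary}\label{Cor:conv}
The limit $a_*=\lim_{v\to\infty}\psi_\Ah(v)$ exists. The function $\psi_*:=\psi_{r_+,a_*}$ is a static black hole of mass at most $M$, and part (b) of Definition \ref{Def:settle} holds.
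\end{corollary}

\begin{proof}
Apply Proposition \ref{Pr:comp} with $v_1=v/2$ and $v_2=v$. Then $D_1\lesssim1$, while $\delta\to0$ and $\rho\to r_+$ as $v\to\infty$. So for every $R$ the right-hand side tends to zero. For large $v$ the ingoing cone reaches $r=R$. The function $\psi_\Ah$ is bounded by \eqref{tail} and Proposition \ref{Pr:red}.

If $a$ is a limit point of $\psi_\Ah$, then $m_{r_+,a}(R)$ is a limit of values of $m=\frac12(r-h/k)\le M$. Hence $\mu(r_+,a)\le M$. The limit points form an interval, so by Corollary \ref{Cor:discrete}(i) there is only one. This proves convergence for $r\le R$. The bound $\psi^2\lesssim1/r$ from \eqref{tail} passes to the limit. It shows that $\psi_*(\infty)=0$ and that $\psi^v\to\psi_*$ uniformly.
\end{proof}

\subsection{The event horizon and null infinity}
Let $u_H:=\lim_{v\to\infty}u_\Ah(v)$, so that $[0,u_H]\times[0,\infty)\subset\mc R$.

\begin{lemma}\label{Le:scri}
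We have $u_H>0$, and part (a) of Definition \ref{Def:settle} holds. If $u$ is reparametrized to be Bondi time, then $e^{-4M/r}\le A/r_v\le1$ for $r\ge4M$.
\end{lemma}

\begin{proof}
Suppose $r(u_H,v)>2M$ for some $v$. Then $r(u,v)>2M$ for some $u\in(u_H,u_\Ah(v))$. The outgoing ray through $(u,v)$ later meets $\Ah$, at a radius larger than $2M$, which is impossible. So $r\le2M$ on $u=u_H$, and in particular $u_H>0$.

By \eqref{kh}, $(r^2)_v\ge2q_0(r-r_+)$. Hence along each outgoing ray with $u\le u_H$, the limit of $r$ is either $r_+$ or $\infty$. For $u=u_H$ it is $r_+$. For $u<u_H$, the difference $r(u,v)^2-r(u_H,v)^2$ is positive, and it increases in $v$ because $h_u<0$. So the limit is $\infty$.

For $u<u_H$, Equations \eqref{E1} and \eqref{mass} give
\[
0\le\Big(\log\frac{A}{r_v}\Big)_v=\frac{\kappa\theta^2}{rr_v}\le\frac{2m_v}{rN}.
\]
Thus $A/r_v$ increases to a finite limit as $v\to\infty$, locally uniformly in $u$. Bondi time is the $C^1$ parameter, starting from $0$ on $\Cout$, for which this limit equals $1$. The stated bounds follow. In this parameter $-r_u=NA/r_v\le1$. Its range therefore has length at least $r(0,v)-2M$ for every $v$, and is infinite.
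\end{proof}

\subsection{The final Bondi mass}\label{Sec:Bondi}
In this subsection $u\in[0,\infty)$ is Bondi time, and integrals in $r$ are taken along outgoing cones. By \eqref{mass}, the Bondi mass $M_B(u)$ is nonincreasing. Let $M_\infty$ be its limit.

\begin{proposition}\label{Pr:Bondi}
We have $M_\infty=\mc M[\psi_*]$.
\end{proposition}

\begin{proof}
Let $\Phi(r,\psi)=\int_0^\psi\sqrt{w(r,s)}\,ds$ and $\varphi(u,v)=\Phi(r,\psi)$. Then $\varphi_v=\theta+\Phi_rr_v$. On differentiating in $u$, the terms containing $\zeta$ cancel by \eqref{key}, and
\[
\varphi_{uv}=-A\Big(f+N\Phi_{rr}+\frac{q-N}{r}\Phi_r\Big).
\]
We work in $r\ge R$, where $R>\max\{r_1,4M\}$ is large. The constants below do not depend on $R$. In this region $\psi^2$ and $q-N$ are $O(r^{-1})$, while $|\Phi_r|\le|\psi|$ and $|\Phi_{rr}|\lesssim|\psi|r^{-3}$. With Lemma \ref{Le:scri} we obtain
\[
\varphi_{uv}=-r_v\Big(\frac{2\varphi}{r^2}+O\Big(\frac{|\varphi|}{r^3}\Big)\Big),\qquad r_u=-1+O(r^{-1}),\qquad r_{uv}=O(r_vr^{-2}).
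\]
Put $\Pi=\varphi_v/r_v$ and $e=\Pi^2+\varphi^2/r^2$. Then $e\simeq(\theta/r_v)^2+V$, so
\begin{equation}\label{e}
\int_R^\infty e\,dr\simeq M_B(u)-m|_{r=R}\le M .
\end{equation}

For $0\le u\le T$ let $\chi=\min\{(r-R)_+,T-u\}$. On $r>R$ we have $\chi\le r$ and $\chi_u=-1+O(r^{-1})$ almost everywhere. Hence
\[
\Big(\chi\frac{\varphi_v^2}{r_v}\Big)_u=r_v\Big(-\Pi^2-\frac{4\chi}{r^2}\varphi\,\Pi+O\Big(\frac er\Big)\Big).
\]
We integrate over $[0,T]\times[0,v']$. The middle term is integrated by parts along outgoing cones, using $2\varphi\Pi=d(\varphi^2)/dr$. The resulting boundary term is nonpositive, and $d(\chi/r^2)/dr\le r^{-2}\mathbf 1_{r\le2R}$. Letting $v'\to\infty$ and using \eqref{e}, we find
\[
\int_0^T\!\!\int_R^\infty\Pi^2\,dr\,du\le\int_R^\infty\min\{r,T\}\,\Pi^2|_{u=0}\,dr+2\int_0^T\!\!\int_R^{2R}\frac{\varphi^2}{r^2}\,dr\,du+\frac{CT}{R}.
\]
The first term on the right is $o(T)$ by dominated convergence. Moreover, by Hardy's inequality,
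\[
\int_R^\infty\frac{\varphi^2}{r^2}\,dr\le\frac2R\varphi^2|_{r=R}+4\int_R^\infty\Pi^2\,dr .
\]
If $u\to\infty$ with $R\le r\le2R$, then $v\to\infty$, because $r\le2M$ on the event horizon. So Corollary \ref{Cor:conv} applies there. Dividing by $T$ and letting $T\to\infty$, we conclude from \eqref{e} that
\[
0\le M_\infty-m_*(R)\lesssim\frac1R+R\psi_*(R)^2+\int_R^{2R}\psi_*^2\,dr .
\]
By \eqref{tail}, applied to $\psi_*$ with its own mass, the right-hand side tends to zero as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:final}]
Combine Corollary \ref{Cor:conv}, Lemma \ref{Le:scri} and Propositions \ref{Pr:Bondi} and \ref{Pr:bald}.
\end{proof}

\section{Stability and formation of hair}

We will need to approximate profiles by initial data. Any profile is a limit of smooth ones in the norm $\|r\psi'\|_{L^2}$, and the masses converge. If we smooth $\psi'-\psi_*'$ separately on $[r_0,r_1]$ and $[r_1,\infty)$, we obtain initial data without increasing its supremum on the first interval.

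\subsection{The stability criterion}
The last assertion of Theorem \ref{Th:crit} is the following statement about ODEs, which is proved in Appendix \ref{AppB}.

\begin{proposition}\label{Pr:Jacobi}
If $J$ is positive and unbounded, then \eqref{Penrose} holds.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th:crit}]
Write $M_*=\mc M[\psi_*]$ and assume \eqref{Penrose}. We may take $\eps_0$ small.

\emph{Step 1: the horizon radius is controlled by the mass.} Let $\psi$ be a profile with inner radius $\rho\ge b$ and $d(\psi)\le\eps_0$. Extend it continuously to $[b,\rho]$ by $\psi_*$ plus a constant. The extension $\tilde\psi$ satisfies $d(\tilde\psi)\le\eps_0$, so $\mc M[\tilde\psi]\ge M_*$. By \eqref{K}, the function $2\tilde K(m-\tilde m)$ is constant on $[\rho,\infty)$, with value $\int_b^\rho\tilde Kq\gtrsim\rho-b$. Since $\tilde K(\infty)\lesssim1$, we obtain
\begin{equation}\label{room}
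\rho-b\lesssim\mc M[\psi]-M_* .
\end{equation}

\emph{Step 2: the solution stays close.} By Corollary \ref{Cor:discrete}(i), there is a compact neighborhood $I$ of $a_*$ in which $a_*$ is the only point with $\mu(b,a)\le M_*$. Let $\eps<\eps_0$ be so small that every profile with $d\le\eps$ takes a value in $I$ at its inner radius.

Suppose there are data $\psi_0^j$ with $d(\psi_0^j)\to0$ whose solutions leave $\{d\le\eps\}$. Since $d(\psi^v)$ is continuous in $v$, there are times $v_j$ at which the evolved profiles, which we call $\psi_j$, satisfy $d(\psi_j)=\eps$. We have $\mc M[\psi_j]=\mc M[\psi_0^j]\to M_*$. By \eqref{room} and the monotonicity of $r_\Ah$, the inner radius of $\psi_j$ tends to $b$.

Apply Section \ref{Sec:comp} to the $j$-th solution on the interval $[0,v_j]$. The constants are uniform in $j$, and the parameters satisfy $\rho_j\to b$, $\delta_j\to0$ and $a_j\in I$. By Lemma \ref{Le:static} and \eqref{drift},
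\begin{equation}\label{aj}
D_1\lesssim d(\psi_0^j)+|a_j-a_*|\lesssim d(\psi_0^j)+\sqrt{\delta_j}\,(1+\sqrt{v_j}).
\end{equation}
Hence the right-hand side in Proposition \ref{Pr:comp} tends to zero for every $R$.

Pass to a subsequence along which $a_j\to a\in I$, and $v_j$ is either bounded or tends to infinity. In the first case $a=a_*$ by \eqref{aj}. In the second case, \eqref{kh} gives $h\gtrsim r_1-b$ on $\Cout$ up to time $v_j$, so that $r(0,v_j)\to\infty$. Proposition \ref{Pr:comp} then yields $m_{b,a}(R)\le M_*$ for every $R$, and again $a=a_*$.

It follows that $\psi_j-\psi_*\to0$ in $C^1$ on the ingoing part of $\Sigma_{v_j}\cap\{r\le R\}$. This part contains all radii up to $r_1$ if $R\ge r_1$. On the outgoing part $\psi_j=\psi_0^j$. Thus $\psi_j-\psi_*\to0$ in $H^1$ on $\{r\le R\}$, and $m_j(R)\to m_*(R)$. For large $R$, \eqref{tail} gives
\[
\limsup_{j\to\infty}\int_R^\infty r^2\psi_j'^2\,dr\le\frac4\kappa\big(M_*-m_*(R)\big).
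\]
Letting $R\to\infty$, we obtain $d(\psi_j)\to0$, a contradiction.

So $d(\psi^v)\le\eps$ for all $v$ once $d(\psi_0)$ is small. By Theorem \ref{Th:final} the solution settles down, and the limit satisfies $d\le\eps$ by Fatou's lemma.

\emph{Step 3: the converse.} Suppose that $\psi_*$ is asymptotically stable and that \eqref{Penrose} fails for every $\eps_0$. After smoothing, there are initial data with inner radius $b$, mass less than $M_*$ and $d\to0$. Their final states have parameters $(\rho_j,a_j)\to(b,a_*)$ by stability. By Theorem \ref{Th:final}, $\rho_j\ge b$ and $\mu(\rho_j,a_j)<M_*$. This contradicts Corollary \ref{Cor:discrete}(ii).
\end{proof}

\subsection{An energy barrier}
From now on $n$ and $M$ are as in Theorem \ref{Th:main}. Set
\[
\rho_0:=2M-\frac{\kappa}{16M},\qquad\rho_1:=2M-18\kappa n^2 .
\]
The assumptions imply $\ell<\frac{31}{16}M\le\rho_0<\rho_1$. Let $\mc X_n$ be the set of profiles with inner radius $r_0>\rho_0$, mass at most $M$, and $|\psi(4M)-n\pi|<\pi/2$.

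\begin{lemma}\label{Le:barrier}
A profile with $r_0>\rho_0$ and $\mc M[\psi]\le M$ satisfies $\cos\psi(4M)\ne0$. Consequently, initial data in $\mc X_n$ settle down to a static black hole in $\mc X_n$.
\end{lemma}

\begin{proof}
Put $c=\cos\psi$ and suppose $c(4M)=0$. Since $N\ge\frac12$ for $r\ge4M$,
\[
M-\frac{r_0}{2}\ge\frac\kappa2\int_{4M}^{8M}\Big(c'^2+\frac{(1-c^2)^2}{r^2}\Big)dr .
\]
If $|c|$ reaches $\frac12$ on $[4M,8M]$, the first term has integral at least $\frac1{16M}$. Otherwise the second has integral at least $\frac9{128M}$. In both cases $M-r_0/2\ge\kappa/(32M)$, that is, $r_0\le\rho_0$. This proves the first claim.

The first claim applies to every $\psi^v$ and to the final state, because the inner radius does not decrease and the mass does not increase. Since $\psi^v(4M)$ is continuous in $v$ and converges, the second claim follows.
\end{proof}

\begin{lemma}\label{Le:test}
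There is a smooth function $\psi^\sharp$ on $[0,\infty)$, equal to $n\pi$ on $[0,4M]$ and to $0$ for large $r$, for which $\int_0^\infty(\frac12w\psi'^2+V)\,dr<9n^2$.
\end{lemma}

\begin{proof}
Take first the function which passes linearly from $n\pi$ to $0$ on $[4M,4M+1]$. Since $\int_0^\infty x^{-2}\sin^4x\,dx=\pi/4$ and $M\le\frac1{300}$, the integral is at most
\[
\frac{n^2\pi^2}{2}\Big(\frac43+4M+16M^2\Big)+\frac12+\frac{|n|\pi^2}{8}<8.4\,n^2 .
\]
Now smooth the two corners.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{Th:main}(i)]
By \eqref{Mbound}, the restriction of $\psi^\sharp$ to $[\rho_1,\infty)$ belongs to $\mc X_n$. By Lemma \ref{Le:barrier}, the set $\mc X_n$ therefore contains static black holes. Let $b\in(\rho_0,2M]$ be the supremum of their horizon radii.

Along a maximizing sequence the horizon values are bounded, since $\psi(4M)$ and $Y$ are. A subsequence converges locally to some $\psi_*=\psi_{b,a_*}$ with $\mu(b,a_*)\le M$. We have $\psi_*(\infty)=0$ by \eqref{tail}, and $|\psi_*(4M)-n\pi|\le\pi/2$. Equality is excluded by Lemma \ref{Le:barrier}. Hence $\psi_*\in\mc X_n$.

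We claim that every profile $\psi$ with inner radius $b$ and $|\psi(4M)-n\pi|<\pi/2$ has mass at least $M$. If not, smooth it and restrict it to $[b+\eps,\infty)$ with $\eps>0$ small. By continuity of $\mc M$, this gives initial data in $\mc X_n$. Their final state lies in $\mc X_n$ and has horizon radius at least $b+\eps$, contrary to the choice of $b$.

Taking $\psi=\psi_*$ shows that $\mc M[\psi_*]=M$. The claim then implies \eqref{Penrose}, and $\psi_*$ is asymptotically stable by Theorem \ref{Th:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}(ii)]
On the initial cone, $m$ solves \eqref{constraint} and vanishes on $[0,3M]$. By \eqref{K}, $N>0$, so no sphere of the cone is trapped or marginally trapped. Fix $\rho_2\in(\rho_0,\rho_1)$. For $\sigma\in(0,M)$ consider the open conditions
\begin{equation}\label{open}
m(\infty)<M,\qquad 2m(3M+\sigma)>\rho_2,\qquad|\psi_0(4M)-n\pi|<\pi/2 .
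\end{equation}

They can be met for all small $\sigma$. Indeed, let $\beta\in C_c^\infty(0,1)$ and
\[
\psi_0(r)=\psi^\sharp(r)+\sqrt\sigma\,\beta\Big(\frac{r-3M}{\sigma}\Big).
\]
By \eqref{K}, $2m(3M+\sigma)\to3M\big(1-\exp(-3M\kappa\|\beta'\|_{L^2}^2)\big)$ as $\sigma\to0$. Choose $\beta$ so that this limit is $\rho_1$. For small $\sigma$, Lemma \ref{Le:test} then gives $m(\infty)<\rho_1/2+9\kappa n^2=M$.

Now take any data satisfying \eqref{open}. The part $r\le3M$ of the cone develops into a region of Minkowski space. To its future we solve the problem of Section \ref{Sec:first} with $u_1=3M-\rho_0$ and
\[
(r,A,\psi)|_{\Cin}=(3M-u,1,n\pi),\qquad(r,A,\psi)|_{\Cout}=(3M+v,K(r),\psi_0(r)),
\]
where $K(3M)=1$. Lemma \ref{Le:closed} applies with $r_0=\rho_0$.

We estimate the solution on the compact set $\mc R\cap\{v\le\sigma\}$, with constants depending only on $M$ and $\kappa$. On $\Cout$ we have $N\ge\frac13$. Hence $k\le3$ there, and $\int\theta(0,v)^2dv\le6M/\kappa$. As in the proof of Lemma \ref{Le:closed}, it follows that $|r_u|\simeq1$ and $A+r_v\lesssim1$. Let $z=\max|\zeta|$. Since $\zeta=0$ on $\Cin$, the system \eqref{key} gives
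\[
|\theta(u,v)|\lesssim|\theta(0,v)|+1+z,\qquad z\lesssim\sqrt\sigma+\sigma z .
\]
For small $\sigma$ we conclude that $|\zeta|+|\psi-n\pi|\lesssim\sqrt\sigma$. Therefore
\[
|m_u|=\kappa\Big(\frac{N\zeta^2}{2|r_u|}+V|r_u|\Big)\lesssim\sigma .
\]
Thus $r\ge2m\ge\rho_2-C\sigma$ on $\mc R\cap\{v=\sigma\}$. If $(u_1,\sigma)$ belonged to $\mc R$, we would also have $r(u_1,\sigma)\le\rho_0+C\sigma$. We fix $\sigma$ so small that these two bounds are incompatible.

The segment $\mc R\cap\{v=\sigma\}$ then ends at a marginally trapped sphere of radius greater than $\rho_0$. Together with $\{0\}\times[\sigma,\infty)$, it carries initial data in $\mc X_n$, up to a reparametrization of $u$ and $v$. Lemma \ref{Le:barrier} completes the proof.
\end{proof}

\appendix

\section{Derivation of the equations}\label{AppA}
For a co-rotational map, the eigenvalues of $S$ are $0$, $-\psi_u\psi_v/A$ and, twice, $\sin^2\psi/r^2$. The volume element is $2Ar^2\,du\,dv\,d\omega$. So the matter part of \eqref{action} equals
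\[
4\pi\int\big(w\psi_u\psi_v-2AV\big)\,du\,dv,
\]
whose Euler--Lagrange equation is \eqref{E4}. Einstein's equations are $G_{\mu\nu}=2\kappa T_{\mu\nu}$, where
\[
T_{uu}=\frac{w\psi_u^2}{r^2},\quad T_{uv}=\frac{2AV}{r^2},\quad G_{uu}=-\frac{2A}{r}\Big(\frac{r_u}{A}\Big)_u,\quad G_{uv}=\frac{2}{r^2}\big((rr_v)_u+A\big),
\]
and the $vv$-components are analogous. This gives \eqref{E1} and \eqref{E2}. The angular components give \eqref{E3}.

The second constraint in \eqref{E1} states that $Z:=h_v-r_v^2-h(\log A)_v+\kappa\theta^2$ vanishes. By \eqref{E2} and \eqref{key},
\[
Z_u=-h\Big((\log A)_{uv}+\frac{2r_{uv}}{r}-\frac{2\kappa AV_r}{r}+2\kappa\psi_u\psi_v\Big),
\]
which is zero by \eqref{E3}. Hence this constraint propagates, and by symmetry so does the first.

\section{Proof of Proposition \ref{Pr:Jacobi}}\label{AppB}
We use Weierstrass' method of fields of extremals. The index $b$ is dropped from the notation.

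\emph{Step 1: the field.} Let $X_a$ be the vector \eqref{X} associated with $\psi_a$. The unstable eigenvector at $X=0$ is $(0,0,1,1)$. Choose a narrow convex cone $\mc K$ around it, and then a small ball $\mc U$ around $0$. Along orbit segments in $\mc U$, the linearized flow preserves $\mc K$, and its solutions $\xi\in\mc K$ satisfy $|\xi|\lesssim\xi_3$ and $d\xi_3/d\tau\ge\xi_3/2$.

The vector $\partial_aX_a|_{a=a_*}$ solves a linear system whose matrix converges to the linearization at $0$. It is unbounded and its third component $J$ is positive. So its direction converges to that of $(0,0,1,1)$. We can therefore choose $R$ and $\eta>0$ such that $X_{a_*}(r)\in\frac12\mc U$ for $r\ge R$ and, for $|a-a_*|\le\eta$,
\[
\partial_a\psi_a>0\ \text{ on }[b,R],\qquad X_a(R)\in\mc U,\qquad\partial_aX_a(R)\in\mc K .
\]
Let $r\ge R$. As long as the orbits $X_{a'}$ with $a'$ between $a_*$ and $a$ remain in $\mc U$, we have $\partial_a\psi_a\gtrsim r^{1/2}$, the function $|\psi_a-\psi_*|$ is nondecreasing in $r$, and $|X_{a'}-X_{a_*}|\lesssim|\psi_a-\psi_*|$. If $\eps$ is small, these orbits thus remain in $\mc U$ until $|\psi_a-\psi_*|$ reaches $\eps$. We also take $\eps<|\psi_{a_*\pm\eta}-\psi_*|$ on $[b,R]$.

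It follows that the graphs of the $\psi_a$, each stopped once $r\ge R$ and $|\psi_a-\psi_*|\ge\eps$, foliate the tube $|\psi-\psi_*|<\eps$ smoothly. Any profile on $[b,\infty)$ lying in this tube can be written as $\psi(r)=\psi_{a(r)}(r)$. Here $a(\cdot)$ is continuous and piecewise smooth, and $|a(r)-a_*|\lesssim r^{-1/2}$.

\emph{Step 2: the inequality.} Let $\hat m(r)$, $\hat N(r)$ and $p(r)$ be the values of $m_a(r)$, $N_a(r)$ and $\psi_a'(r)$ at $a=a(r)$. Then $\psi'-p=a'\,\partial_a\psi_a$. By \eqref{constraint} and \eqref{firstlaw},
\[
\hat m'=\kappa\big(\tfrac12\hat Nwp^2+V\big)+\kappa\hat Nwp\,(\psi'-p).
\]
Subtract this from \eqref{constraint} for $\psi$, and use $N-\hat N=-2(m-\hat m)/r$. The result is
\[
\big(K(m-\hat m)\big)'=\frac\kappa2K\hat Nw\,(\psi'-p)^2\ge0 .
\]
Since $m(b)=\hat m(b)$, we obtain $\mc M[\psi]\ge\hat m(r)\ge m_{a(r)}(s)$ for $b\le s\le r$. Letting first $r\to\infty$ and then $s\to\infty$ gives $\mc M[\psi]\ge\mc M[\psi_*]$. As $d$ controls $\sup|\psi-\psi_*|$, this proves \eqref{Penrose}. \qed

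\end{document}
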